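# The two-dimensional Kawasaki–Kac model converges to the stochastic Cahn–Hilliard equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that near criticality the magnetisation of the two-dimensional Ising–Kac model under Kawasaki dynamics converges to the renormalised Cahn–Hilliard equation driven by the divergence of space-time white noise. This is the two-dimensional case of a conjecture of Giacomin, Lebowitz and Presutti. The convergence holds on every finite time interval, for general reversible exchange rates, and out of equilibrium, with no assumption on the initial entropy.

## 1. Introduction

### 1.1 The problem and earlier work

Since Cook [3], stochastic models of phase separation in alloys have usually been obtained by adding a noise to a deterministic equation. Cornalba [4] did this for the nonlocal Cahn–Hilliard equation and proved well-posedness for a postulated trace-class noise. The reason to study nonlocal equations is that Giacomin and Lebowitz [7] derived one from a microscopic alloy, the Ising–Kac model with Kawasaki dynamics. Which nonlinear stochastic equation does this alloy actually obey? Giacomin, Lebowitz and Presutti [8] conjectured that near the critical point it is the stochastic Cahn–Hilliard equation with conservative white noise.

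The best previous results are the following.

- For the non-conservative Glauber dynamics, convergence to the dynamical $\Phi^4$ model is known in dimension one [2, 6], two (Mourrat–Weber [15]) and three (Grazieschi–Matetski–Weber [10]).
- For Kawasaki dynamics in dimension one, where no renormalisation is needed, Iberti [12] obtained partial results and Wu [17] treated an SPDE model of the particle system. A recent preprint of Zhang [19] treats the one-dimensional particle system itself.
- In dimension two, Röckner, Yang and Zhu [16] constructed global weak solutions of the expected limit, with the conjecture as a motivation. See also Yamazaki [18] and the preprint [20].

To my knowledge, no convergence result of this kind was known for Kawasaki dynamics in a dimension where the limit is singular. We prove one in dimension two. Dimension three is not treated.

### 1.2 The model

Let $L\to\infty$ be an integer, $\gamma=L^{-1/2}$, $\Lambda=(\mathbb Z/L\mathbb Z)^2$ and $\mathbb T^2=(\mathbb R/\mathbb Z)^2$. Frequencies $k$ on $\mathbb T^2$ range over $2\pi\mathbb Z^2$.

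Fix a radial $J\in C_c^\infty(\mathbb R^2)$ with $J\ge0$, $\int J=1$ and $\int|x|^2J=4$. Let $K$ be the $L$-periodisation of $\gamma^2J(\gamma\,\cdot)$, normalised so that $\sum_\Lambda K=1$. For $\sigma\in\{\pm1\}^\Lambda$ put
$$h=K*\sigma,\qquad H(\sigma)=-\tfrac12\sum_x\sigma_xh_x,\qquad \mu(\sigma)\propto e^{-\beta H(\sigma)}.$$

Fix a locally Lipschitz $\Phi:\mathbb R\to(0,\infty)$ with $\Phi(0)=1$ and $\Phi(E)=e^{-E}\Phi(-E)$. The Metropolis and heat-bath rates are examples. The Kawasaki process $\sigma(s)$ exchanges the spins across each nearest-neighbour bond $b=\{x,y\}$ at rate
$$c_b(\sigma)=\Phi\big(\beta H(\sigma^{xy})-\beta H(\sigma)\big).$$
It is reversible for $\mu$. Fix $A\in\mathbb R$ and take
$$\beta=1+\gamma^2\big(\mathfrak c_\gamma+J(0)+A\big),\qquad \mathfrak c_\gamma=\sum_{k\ne0}\mathsf g_\gamma(k),\qquad \mathsf g_\gamma(k)=\frac{\gamma^2\hat J(\gamma k)^2}{1-\hat J(\gamma k)}.\tag{1.1}$$
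Here $\mathfrak c_\gamma$ is of order $\log L$. The rescaled magnetisation is
$$X_\gamma(t)=\mathcal K\sigma(\gamma^{-6}t),\qquad \mathcal Kf(x)=\gamma^{-1}\sum_{y\in\Lambda}K(Lx-y)f(y),\quad x\in\mathbb T^2 .$$

On $\Lambda$, the norms $\|\cdot\|_p$ and the pairing $\langle\cdot,\cdot\rangle$ use counting measure, and $\nabla,\Delta$ are unscaled lattice operators. Define
$$N(f)=\max_{\emptyset\ne E\subset\Lambda}\frac{|\sum_{x\in E}f(x)|}{\gamma|E|+|\partial E|}=\sup_{\psi\neq0}\frac{|\langle\psi,f\rangle|}{\gamma\|\psi\|_1+\|\nabla\psi\|_1},\tag{1.2}$$
where $\partial E$ is the edge boundary. The equality follows by decomposing $\psi$ into level sets.

### 1.3 Results

The limit equation is
$$\partial_tX=\Delta\Big(-\Delta X+\tfrac13:\!X^3\!:-AX\Big)+\sqrt2\,\nabla\cdot\dot W,\qquad X(0)=X_0,\tag{1.3}$$
where $\dot W$ is an $\mathbb R^2$-valued space-time white noise. We interpret it as in Da Prato–Debussche [5].

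Let $\mathcal C^\alpha$ be the closure of the smooth functions in $B^\alpha_{\infty,\infty}(\mathbb T^2)$. Fix a smooth radial $\chi$ with $1_{B_1}\le\chi\le1_{B_2}$, and let $\Pi_n$ be the multiplier $\chi(k/n)$. With $\mathfrak c^{(n)}=\sum_{k\ne0}\chi(k/n)^2|k|^{-2}$, put
$$\mathcal W_n^2(f)=(\Pi_nf)^2-\mathfrak c^{(n)},\qquad \mathcal W_n^3(f)=(\Pi_nf)^3-3\mathfrak c^{(n)}\Pi_nf .$$
Let $Z_1$ solve $\partial_tZ_1=-\Delta^2Z_1+\sqrt2\nabla\cdot\dot W$ with $Z_1(0)=0$, and let $Z_m=\lim_n\mathcal W_n^m(Z_1)$ for $m=2,3$. By standard Gaussian estimates, recalled in Section 6, almost surely
$$Z_1\in C([0,T];\mathcal C^{-\alpha}),\qquad Z_2,Z_3\in L^p(0,T;\mathcal C^{-\alpha})\qquad\text{for all }\alpha>0,\ p,T<\infty.\tag{1.4}$$
Write $\mathbf Z=(Z_1,Z_2,Z_3)$. The solution of (1.3) is $X=Z_1+v$, where
$$v(t)=e^{-t\Delta^2}X_0+\int_0^t\Delta e^{-(t-r)\Delta^2}\mathcal F(v,\mathbf Z)(r)\,dr,\tag{1.5}$$
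$$\mathcal F(v,\mathbf Z)=\tfrac13v^3+v^2Z_1+vZ_2+\tfrac13Z_3-A(v+Z_1).$$

**Theorem 1.** *There is an absolute constant $\nu_0>0$ such that the following holds for $0<\nu\le\nu_0$. Suppose that $X_\gamma(0)\to X_0$ in law in $\mathcal C^{-\nu}$ and that*
$$\mathbb P\big(N(\sigma(0))\le\gamma^{-\nu}\big)\to1.\tag{1.6}$$
*Then for every $T<\infty$, $X_\gamma$ converges in law in $D([0,T];\mathcal C^{-\nu})$ to the solution of (1.3), with $\dot W$ independent of $X_0$.*

Condition (1.6) says that the alloy is initially well mixed. Deterministic initial configurations are allowed. So are independent fair spins, which describe a quench from infinite temperature. Every $X_0\in\mathcal C^{-\nu}$ arises from a product measure (Section 7.2).

The proof requires global regularity for the limit. The global solutions of [16, 18] are weak solutions, and both papers point out that their estimates do not reach the mild class. We therefore prove the following.

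**Theorem 2.** *Let $0<\nu\le1/100$ and $X_0\in\mathcal C^{-\nu}$, and let $\mathbf Z$ be any triple satisfying (1.4). Then (1.5) has a unique solution $v\in C((0,\infty);\mathcal C^{2\nu})$ with $t^\nu\|v(t)\|_{\mathcal C^{2\nu}}\to0$ as $t\to0$. It belongs to $C([0,\infty);\mathcal C^{-\nu})$.*

### 1.4 Method

Under Glauber dynamics the drift is, up to self-interaction, linear in $\sigma$ plus a function of $h$. The Kawasaki current contains the non-gradient term $\sigma_x\sigma_y(h_x-h_y)$. This term has size $\gamma^2$ and must be identified to precision $o(\gamma^5)$.

An exact identity writes the current as the gradient of the Glauber drift, plus terms that are antisymmetric under a spin flip or an exchange. Flips are not available to the dynamics. We move them to distant sites by exchanges, preserving the antisymmetry exactly, and gain smallness by averaging. The resulting bounds are exponential. They are strong enough to absorb the entropy that remains after a short initial layer.

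Replacement over successive scales is in the spirit of Gonçalves–Jara [9], and the entropy and Feynman–Kac tools are classical [13]. The scaling of space and amplitude, and the device of modifying the noise after a stopping time, follow [15]. The solution-dependent frequency cutoff in Section 2 is in the spirit of Hairer–Rosati [11].

**Conventions.** Constants in $\lesssim$ do not depend on $\gamma$, which is always small. The symbol $O(\gamma^\infty)$ means $O(\gamma^n)$ for every $n$. We write $a\preceq b$, or $a=\tilde O(b)$, if $|a|\lesssim\gamma^{-C\nu}b$ with an absolute constant $C$. Only finitely many such $C$ occur, and we choose $\nu_0\le10^{-4}$ so that every $C\nu_0$ is below $10^{-3}$. The Littlewood–Paley blocks are $P_j$. We use the standard Besov embedding and product estimates [1].

## 2. Proof of Theorem 2

**Local theory.** Write $|\mathbf Z|=\sum_m\|Z_m\|_{\mathcal C^{-\nu}}$. With norms of $v,v'$ taken in $\mathcal C^{2\nu}$,
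$$\|\mathcal F(v,\mathbf Z)-\mathcal F(v',\mathbf Z')\|_{\mathcal C^{-\nu}}\lesssim(1+\|v\|+\|v'\|)^2\big[(1+|\mathbf Z|)\|v-v'\|+|\mathbf Z-\mathbf Z'|\big].\tag{2.1}$$
As maps $\mathcal C^{-\nu}\to\mathcal C^{2\nu}$ and for bounded $t$, the operators $e^{-t\Delta^2}$ and $\Delta e^{-t\Delta^2}$ have norms $O(t^{-3\nu/4})$ and $O(t^{-2/3})$. Hölder's inequality gives
$$\int_0^t(t-r)^{-2/3}r^{-3\nu}a(r)b(r)\,dr\lesssim t^{1/6-3\nu}\|a\|_{L^{12}(0,t)}\|b\|_{L^{12}(0,t)}.\tag{2.2}$$
Contraction in the norm $\sup_t t^\nu\|v(t)\|_{\mathcal C^{2\nu}}$ now gives a unique maximal solution with the stated behaviour at $0$. By smoothing, it is locally bounded in $\mathcal C^{3/2}$ at positive times.

Suppose that its lifetime $T^*$ is finite. It suffices to bound $v$ in $\mathcal C^{1/4}$ near $T^*$. We work on $I=[t_0,T']$, where $0<t_0<T'<T^*$, with constants independent of $T'$. Set $\alpha=1/100$, $B^s_p=B^s_{p,\infty}$ and $f=\mathcal F(v,\mathbf Z)-v^3/3$. Let
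$$\mathcal Ig(t)=\int_{t_0}^t\Delta e^{-(t-r)\Delta^2}g(r)\,dr.$$
The inequalities of Bernstein and Young give
$$\|\mathcal IP_jg\|_{L^qL^q}\lesssim2^{j(-2+6/p-6/q)}\|P_jg\|_{L^pL^p},\qquad p\le q.\tag{2.3}$$

**Step 1: an $L^4L^4$ bound.** The mean $\bar v$ is constant, and
$$\tfrac12\tfrac d{dt}\|v-\bar v\|_{\dot H^{-1}}^2+\|\nabla v\|_{L^2}^2+\tfrac13\int v^3(v-\bar v)=-\int f\,(v-\bar v).$$
Let $E=1+\|\nabla v\|_{L^2}^2+\|v\|_{L^4}^4$. For $m\le3$,
$$\Big|\int v^mZ_i\Big|\lesssim\|Z_i\|_{\mathcal C^{-\alpha}}\|v^m\|_{L^1}^{1-\alpha}\|v^m\|_{W^{1,1}}^{\alpha}\lesssim\|Z_i\|_{\mathcal C^{-\alpha}}E^{(3+\alpha)/4}.$$
Young's inequality and (1.4) give $\|v\|_{L^4L^4}\lesssim1$.

**Step 2: a critical bound.** Let $M=2+\|v\|_{L^6L^6}+\|v\|_{L^5B_5^{1/5}}$. The product estimates give
$$\|f\|_{L^{5/2}B^{-\alpha}_{5/2}}\lesssim M^2,\qquad \|f\|_{L^2B_2^{-\alpha}}\lesssim M^{10\alpha}.\tag{2.4}$$
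For the second bound we used Step 1 and $\|v^2\|_{B_2^{2\alpha}}\lesssim\|v\|_{L^4}^{2-10\alpha}\|v\|_{B_4^{1/5}}^{10\alpha}$.

Take $n=M^8$, $v_1=\mathcal I(1-\Pi_n)f$ and $v_2=v-v_1$. By (2.3) and (2.4),
$$\|v_1\|_{L^6L^6}+\|v_1\|_{L^5B_5^{1/5}}\lesssim n^{-3/5+\alpha}M^2\le M^{-2}.$$
We have $\partial_tv_2+\Delta^2v_2=\Delta(v_2^3/3+g)$, where $g=(v^3-v_2^3)/3+\Pi_nf$ satisfies
$$\|g\|_{L^2L^2}\lesssim M^2\|v_1\|_{L^6L^6}+n^\alpha M^{10\alpha}\lesssim M^{18\alpha}.$$
Since $v_2^3/3+g\in L^2L^2$, we may test this equation with $v_2$. The cubic term contributes $-\int v_2^2|\nabla v_2|^2\le0$, so
$$\|v_2\|_{L^\infty L^2}+\|v_2\|_{L^2H^2}\lesssim M^{18\alpha}.$$
These norms control those of $L^6H^{2/3}\subset L^6L^6$ and $L^5H^{4/5}\subset L^5B_5^{1/5}$. Hence $M\lesssim M^{18\alpha}$, and $M\lesssim1$.

**Step 3: a Hölder bound.** By Step 2 we can move $t_0$ towards $T^*$ so that $|I|$ and $\|v\|_{L^6L^6}$ are as small as we wish.

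The operator $\Delta e^{-t\Delta^2}:L^{12/5}\to L^{12}$ has norm $O(t^{-2/3})$. By the Hardy–Littlewood–Sobolev inequality in time,
$$\|\mathcal Iv^3\|_{L^{12}L^{12}}\lesssim\|v\|_{L^6L^6}^2\|v\|_{L^{12}L^{12}}.$$
Also $\|\mathcal If\|_{L^{12}L^{12}}\lesssim1$ by (2.3) and (2.4). Absorbing the small factor bounds $v$ in $L^{12}L^{12}$. Consequently
$$\|v^3/3+f\|_{L^4B_4^{-\alpha}}\le C(t_0)+C|I|^{1/20}\|v\|_{L^\infty L^\infty}.$$
By (2.3), $\mathcal I$ maps $L^4B_4^{-\alpha}$ to $L^\infty\mathcal C^{1/4}$. Absorbing once more bounds $v$ in $L^\infty\mathcal C^{1/4}$. ∎

## 3. The microscopic equation

By Skorokhod representation, conditioning and passage to subsequences, it suffices to prove Theorem 1 for deterministic data with $N(\sigma(0))\le\gamma^{-\nu}$ and $X_\gamma(0)\to X_0$. We assume this from now on.

### 3.1 Good configurations

Let $\Gamma=(\gamma^2-\Delta)^{-1}$. From (1.2),
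$$\tfrac15\|f\|_\infty\le N(f)\le\gamma^{-1}\|f\|_\infty,\qquad N(p*f)\le\|p\|_1N(f),\qquad N(\delta_x)\le1,\tag{3.1}$$
$$N(f)\le\gamma\|\Gamma f\|_\infty+\|\nabla\Gamma f\|_\infty,\qquad \|\nabla^mh\|_\infty\lesssim\gamma^{1+m}N(\sigma).\tag{3.2}$$
The bound on $N(\delta_x)$ uses $\|\psi\|_\infty\le L^{-2}\|\psi\|_1+\|\nabla\psi\|_1$. The first bound in (3.2) uses $\langle\psi,f\rangle=\gamma^2\langle\psi,\Gamma f\rangle+\langle\nabla\psi,\nabla\Gamma f\rangle$.

Let $\mathcal G=\{\sigma:N(\sigma)\le\gamma^{-7\nu}\}$. Call $\sigma$ *good* if $N(\sigma)\le2\gamma^{-7\nu}$. Changing one spin changes $N$ by at most $2$. All our estimates for good configurations therefore survive the change of a bounded number of spins.

### 3.2 The current

Put
$$h'_x=h_x-K(0)\sigma_x,\qquad u_x=\tanh(\beta h_x'),\qquad w_x=\sigma_x-u_x.$$
Then $u_x$ is the $\mu$-conditional mean of $\sigma_x$ given all other spins. With $\mathfrak d=1+K(0)$, define $\mathcal N$ by $w=\mathfrak d(\sigma-h)+\mathcal N$. Taylor expansion and (1.1) give, on good configurations,
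$$\mathcal N=\tfrac13h^3-\gamma^2(\mathfrak c_\gamma+A)h+\tilde O(\gamma^4)=\tilde O(\gamma^3).\tag{3.3}$$

Call a function $V(\sigma)$ *$x$-odd* if $\mu(\sigma)V(\sigma)$ changes sign when $\sigma_x$ is flipped. Call it *$(x,y)$-odd* if $\mu(\sigma)V(\sigma)$ changes sign when $\sigma_x$ and $\sigma_y$ are exchanged. The function $w_x$ is $x$-odd, and $|w_x|\ge c>0$. Hence the $x$-odd functions are exactly the products $gw_x$ with $g$ independent of $\sigma_x$.

For neighbours $x,y$, define the current and its non-gradient part by
$$j_{xy}=c_{\{x,y\}}(\sigma_x-\sigma_y),\qquad R_{xy}=j_{xy}-(w_x-w_y).$$

**Lemma 3.** *There is an exact decomposition*
$$R_{xy}=(\Theta_{xy}-1)w_x-(\Theta_{yx}-1)w_y+V_{xy}.$$
*Here $V_{xy}$ is $(x,y)$-odd, and $\Theta_{xy}$ depends only on spins other than $\sigma_x$ within distance $C/\gamma$ of $x$. On good configurations,*
$$\Theta_{xy}-1=\tfrac12(h_x-h_y)\sigma_y+\tilde O(\gamma^3),\qquad V_{xy}=\tilde O(\gamma^2),\qquad R_{xy}=\tilde O(\gamma^2).$$

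*Proof.* Let $h_x^\circ,h_y^\circ$ be the fields computed with both $\sigma_x$ and $\sigma_y$ omitted. Put $d_{xy}=h_x^\circ-h_y^\circ$ and $\bar h=(h_x^\circ+h_y^\circ)/2$. Then $H(\sigma^{xy})-H(\sigma)=(\sigma_x-\sigma_y)d_{xy}$, so
$$q_{xy}=(\sigma_x-\sigma_y)e^{-\beta(\sigma_x-\sigma_y)d_{xy}/2}$$
is $(x,y)$-odd. The function $\Psi(E)=e^{E/2}\Phi(E)$ is even, and $j_{xy}=\Psi(2\beta d_{xy})q_{xy}$. Define
$$\Theta_{xy}=e^{\beta\sigma_yd_{xy}/2}\,\frac{\cosh\beta h'_x}{\cosh\beta\bar h}.$$
We have $w_x\cosh\beta h_x'=\sigma_xe^{-\beta\sigma_xh_x'}$ and $h_x'=\bar h+d_{xy}/2+K(x-y)\sigma_y$. Therefore
$$\Theta_{xy}w_x=e^{-\beta(\sigma_x-\sigma_y)d_{xy}/2-\beta K(x-y)\sigma_x\sigma_y}\,(\sigma_x-\tanh\beta\bar h).$$
The exponential is unchanged when the labels $x,y$ are interchanged. Subtracting gives
$$\Theta_{xy}w_x-\Theta_{yx}w_y=e^{\beta K(x-y)}q_{xy}.$$
Take $V_{xy}=(\Psi(2\beta d_{xy})-e^{\beta K(x-y)})q_{xy}$. The estimates follow from $d_{xy}=h_x-h_y+O(\gamma^3)=\tilde O(\gamma^2)$, $\bar h=\tilde O(\gamma)$ and $h_x'-\bar h=\tilde O(\gamma^2)$. ∎

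### 3.3 The linear semigroup

Let $p_s$ be the kernel of $\exp(s\,\mathfrak d\,\Delta(1-K*))$ on $\Lambda$. Its symbol is $e^{-s\lambda}$, where
$$\lambda(\xi)=\mathfrak d\,\omega(\xi)(1-\hat K(\xi)),\qquad\omega(\xi)=\textstyle\sum_i2(1-\cos\xi_i),\qquad \xi\in[-\pi,\pi]^2.$$
By Poisson summation, $\hat K(\xi)=\hat J(\xi/\gamma)+O(\gamma^\infty)$, with all derivatives. Moreover $\hat K$ is even, $\hat K(0)=1$, $1-\hat J(\xi)\sim|\xi|^2$ at $0$, and $\hat J<1$ elsewhere. Hence
$$\lambda(\xi)\asymp\frac{|\xi|^4}{(\gamma+|\xi|)^2},\qquad|\partial^m\lambda(\xi)|\lesssim_m|\xi|^{-|m|}\lambda(\xi).\tag{3.4}$$

**Lemma 4.** *Let $\varrho(s)=s^{-1/2}+\gamma^{1/2}s^{-1/4}$. For $m=1,2$ and $1\le q\le\infty$,*
$$\|p_s\|_1\lesssim\log L,\qquad\|\nabla^mp_s\|_q\lesssim\varrho(s)^{m+2-2/q}.$$

*Proof.* Use a smooth dyadic partition of unity in $\xi$, and let $m\in\{0,1,2\}$. By (3.4) and three integrations by parts, the piece $|\xi|\asymp\theta$ contributes to $\nabla^mp_s$ the periodisation of a kernel bounded by
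$$C\theta^{m+2}(1+\theta|x|)^{-3}\exp\big(-cs\theta^4/(\gamma+\theta)^2\big).$$
Only the $O(\log L)$ pieces with $\theta\gtrsim1/L$ contribute, together with the zero mode when $m=0$. For $\theta\ge\varrho(s)$ the exponential is at most $e^{-c(\theta/\varrho(s))^2}$. Sum over $\theta$. ∎

Put
$$s_*=T\gamma^{-6},\qquad\tau=\gamma^{-1.92},\qquad\bar\varrho=\min(\gamma,\varrho).$$
Direct integration gives
$$\int_0^\tau\varrho\lesssim\gamma^{-0.96},\quad\int_0^{s_*}\varrho\lesssim\gamma^{-4},\quad\int_\tau^{s_*}\varrho^4\lesssim\gamma^{1.92},\quad\int_0^{s_*}\bar\varrho^4\preceq\gamma^2,\quad\int_0^{s_*}\|\Delta p_s\|_1ds\lesssim\gamma^{-2}.\tag{3.5}$$

### 3.4 Duhamel's formula

Orient each bond $b=(x,y)$ in a positive coordinate direction, and put $\nabla_b\psi=\psi_y-\psi_x$. Then
$$d\langle\psi,\sigma\rangle=\sum_b\nabla_b\psi\,(j_b\,ds+dM_b).$$
The martingales $M_b$ have jumps $\pm2$, no common jumps, and predictable brackets $d\langle M_b\rangle=2c_b(1-\sigma_x\sigma_y)ds$. Let
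$$\zeta=s_*\wedge\inf\{s:\sigma(s)\notin\mathcal G\}.$$
Let $\tilde M_b=M_b$ until time $\zeta$. Afterwards, continue the $\tilde M_b$ as independent random walks making each of the jumps $\pm2$ at rate $1/4$, so that $d\langle\tilde M_b\rangle=2\,ds$. Define
$$\mathfrak z(s,x)=\sum_b\int_0^s\nabla_bp_{s-r}(\cdot-x)\,d\tilde M_b(r),\qquad\mathcal R(s,x)=\sum_b\int_0^s\nabla_bp_{s-r}(\cdot-x)\,R_b(\sigma(r))\,dr.$$
Since $j_b=-\nabla_bw+R_b$, for $s\le\zeta$ we have
$$\sigma(s)=p_s*\sigma(0)+\mathfrak z(s)+\int_0^s\Delta p_{s-r}*\mathcal N(\sigma(r))\,dr+\mathcal R(s).\tag{3.6}$$
Without $\mathcal R$, this is the mild form of a nonlocal stochastic Cahn–Hilliard equation with chemical potential $\mathfrak d(\sigma-K*\sigma)+\mathcal N$ and conservative noise. The main task is to show that $\mathcal R$ is much smaller than $\gamma$.

We use Burkholder's inequality in the following form. If a martingale $Y$ starts at $0$, has predictable bracket at most $a^2$ and has jumps at most $a'$, then $\|\sup|Y|\|_{L^p}\lesssim_pa+a'$.

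Divide $[0,s_*]$ into $L^{18}$ cells of length $T\gamma^{30}$, and call their endpoints *grid times*. Let $\Omega_0$ be the event that the family $(\tilde M_b)$ has at most one jump in each cell and that $N(\mathfrak z(s))\le\gamma^{-\nu}$ at all grid times.

**Lemma 5.** *We have $\mathbb P(\Omega_0^c)\lesssim\gamma^{16}$, and $\zeta>\tau$ on $\Omega_0$.*

*Proof.* The total jump rate is $O(\gamma^{-4})$. So some cell contains two jumps with probability $O(\gamma^{-6-8+30})$.

By (3.2), to bound $N(\mathfrak z(s))$ it suffices to bound $\langle\psi,\mathfrak z(s)\rangle$ for $3L^2$ functions $\psi$, each satisfying $|\hat\psi(\xi)|\lesssim(\gamma+|\xi|)^{-1}$. This pairing is the terminal value of a martingale with bounded jumps and with bracket at most
$$CL^{-2}\sum_{\xi\ne0}|\hat\psi|^2\,\omega/\lambda\lesssim L^{-2}\sum_{\xi\ne0}|\xi|^{-2}\lesssim\log L.$$
High moments and a union bound prove the first claim.

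On $\Omega_0$, let $s\le\tau\wedge\zeta$ be a grid time. The last two terms of (3.6) have supremum norm $\preceq\gamma^2\int_0^\tau\varrho\lesssim\gamma^{1.04}$. By (3.1), $N(\sigma(s))\lesssim\gamma^{-\nu}\log L$. One further jump cannot take the process out of $\mathcal G$. Hence $\zeta>\tau$. ∎

## 4. Entropy after the initial layer

**Lemma 6.** *The relative entropy of the law of $\sigma(\tau)$ with respect to $\mu$ is $\tilde O(\gamma^{-2.08})$.*

*Proof.* By Lemma 5 and the bound $N\le\gamma^{-1}$, we have $\mathbb EN(\sigma(s))^2\preceq1$ for $s\le\tau$.

Let $\pi$ be the uniform measure and $f=f_s$ the density of $\sigma(s)$ with respect to $\pi$. Write $f^b(\sigma)=f(\sigma^b)$, and set
$$\mathcal H=\pi(f\log f),\qquad\mathcal D=\sum_b\pi\big((\sqrt{f^b}-\sqrt f)^2\big).$$
Using $\log a\le2(\sqrt a-1)$ and $|c_b-1|\lesssim\gamma^2(1+N)$, we get
$$\mathcal H'\le2\sum_b\pi\big(c_b\sqrt f(\sqrt{f^b}-\sqrt f)\big)\le-\tfrac12\mathcal D+2\,\mathbb E\sum_b(c_b-1)^2\le-\tfrac12\mathcal D+\tilde O(1).\tag{4.1}$$

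We use the logarithmic Sobolev inequality for the Bernoulli–Laplace model [14]. For the uniform measure on configurations of $n\ge2$ spins with any prescribed sum,
$$\operatorname{Ent}(\phi^2)\le\frac{C\log n}{n}\sum_{x,y}E\big(\phi(\sigma^{xy})-\phi(\sigma)\big)^2.$$
Partition $\Lambda$ into rectangles $Q$ with sides comparable to $\ell=\sqrt\tau/\log^2L$. Write each transposition in $Q$ as a product of nearest-neighbour ones along a path with at most one turn. This gives a nearest-neighbour inequality on $Q$ with constant $C\ell^2\log L$. Conditionally on the sums $\sigma_Q=\sum_{x\in Q}\sigma_x$, these inequalities tensorise.

The relative entropy of the vector $(\sigma_Q)_Q$ is at most the expectation of minus the logarithm of its $\pi$-probability. By the binomial bound $\pi(\sigma_Q=m)\ge(|Q|+1)^{-1}e^{-m^2/|Q|}$, this is at most
$$\sum_Q\big(\log(|Q|+1)+\mathbb E\sigma_Q^2/|Q|\big).$$
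Since $|\sigma_Q|\lesssim\ell N(\sigma)$, the chain rule for entropy gives
$$\mathcal H\le C\ell^2(\log L)\,\mathcal D+\tilde O(L^2/\ell^2).$$
Combine this with (4.1) and $\mathcal H(0)=L^2\log2$. Gronwall's inequality yields
$$\mathcal H(\tau)\preceq L^2e^{-c\log^3L}+L^2/\tau+\tau\lesssim\gamma^{-2.08}.$$

The entropy relative to $\mu$ equals $\mathcal H(\tau)+\beta\,\mathbb EH(\sigma(\tau))+\log\pi(e^{-\beta H})$. By (1.2) and (3.2), $|H|\lesssim\gamma^{-2}N^2$, which bounds the middle term.

For the last term, let $\mathsf Q$ be the operator with symbol $(1-\gamma^2)|\hat K|$. Then
$$-\beta H\le C\gamma^{-2}\log L+\tfrac12\langle\sigma,\mathsf Q\sigma\rangle.$$
If $g$ is a centred Gaussian vector with covariance $\mathsf Q$, then
$$\pi\big(e^{\langle\sigma,\mathsf Q\sigma\rangle/2}\big)=E\prod_x\cosh g_x\le Ee^{\|g\|_2^2/2}=\det(1-\mathsf Q)^{-1/2}.$$
The logarithm of the right side is at most $C\log L\sum_\xi|\hat K(\xi)|\lesssim\gamma^{-2}\log L$. ∎

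## 5. The replacement estimate

Let $D(\phi)=\sum_b\mu((\phi^b-\phi)^2)$. Let $\|V\|_*$ be the least constant such that
$$|\mu(V\phi^2)|\le\|V\|_*D(\phi)^{1/2}\qquad\text{whenever }\mu(\phi^2)=1.$$
Say that a function $F(\sigma)$ has *type* $(B,B')$ if there is a function $V$ with $\|V\|_*\preceq B$ and with $|F-V|\preceq B'$ on $\mathcal G$. Types add under sums.

**Lemma 7.** *Let $\rho$ be a probability on $\{|x|\le\ell\}$, where $1\le\ell\le2\gamma^{-5/3}$. Suppose that each $V_{xy}$ is $(x,y)$-odd, and that $\sum_{x,y}\rho(y-x)V_{xy}^2\preceq B^2$ on good configurations. Then $\sum_{x,y}\rho(y-x)V_{xy}$ has type $(\ell B,0)$.*

*Proof.* Multiply $V_{xy}$ by the indicator of $\{\sigma\in\mathcal G\text{ or }\sigma^{xy}\in\mathcal G\}$. It remains odd, is unchanged on $\mathcal G$, and is now supported on good configurations. Call the resulting sum $V$.

Oddness gives $\mu(V_{xy}\phi^2)=\mu(V_{xy}\phi(\phi-\phi^{xy}))$. By Cauchy–Schwarz,
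$$|\mu(V\phi^2)|^2\preceq B^2\sum_{x,y}\rho(y-x)\,\mu\big(1_{\rm good}(\phi-\phi^{xy})^2\big).\tag{5.1}$$

Join $x$ to $y$ by a path $x_0,\dots,x_n$ with at most one turn and $n\le2\ell$. Obtain $\sigma^{xy}$ by exchanging across its bonds in the order $1,\dots,n,n-1,\dots,1$. In each intermediate configuration $\eta$, all but two spins have moved by at most one step along the path. Thus, for every $f$,
$$|\langle\eta-\sigma,f\rangle|\le4\|f\|_\infty+\sum_i|f(x_i)-f(x_{i-1})|.$$
For $f=h$ and good $\sigma$, the right side is $O(1+n\gamma^{2-7\nu})=O(1)$. For $f$ a translate of $K$ it is $O(\gamma^2)$, so $\langle\eta-\sigma,K*(\eta-\sigma)\rangle=O(n\gamma^2)=O(1)$. Hence $H(\eta)-H(\sigma)=O(1)$ and $\mu(\sigma)\lesssim\mu(\eta)$.

Each map $\sigma\mapsto\eta$ is a bijection. Telescoping therefore gives
$$\mu\big(1_{\rm good}(\phi-\phi^{xy})^2\big)\lesssim n\sum_{b\in\text{path}}\mu\big((\phi^b-\phi)^2\big).$$
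Summing over translates of the path bounds the sum in (5.1) by $C\ell^2D(\phi)$. ∎

Put $\ell_1=\gamma^{-5/6}$ and $\ell_2=\gamma^{-5/3}$. For $a:\Lambda\to\mathbb R$ write $[a]_p=\|a\|_p+\ell_1\|\nabla a\|_p$. The next proposition is the central estimate.

**Proposition 8.** *For every deterministic $a$ and every lattice unit vector $e$:*

*(i) $\sum_ya_y\sigma_y\sigma_{y+e}$ has type $(\gamma^{-5/6}[a]_2,\ \gamma[a]_1)$;*

*(ii) $\sum_ya_yR_{y,y+e}$ has type $(\gamma^{7/6}[a]_2,\ \gamma^{31/6}[a]_1)$.*

*The corresponding functions $V$ depend linearly on $a$.*

*Proof.* Let $F_y=a_yg_yw_y$, where either $g_y=\sigma_{y+e}$ or $g_y=\gamma^{-2}(\Theta_{y,y+e}-1)$. We claim that
$$\sum_yF_y\quad\text{has type}\quad(\gamma^{-5/6}[a]_2,\ \gamma^{19/6}[a]_1).\tag{5.2}$$
Part (i) follows because $\sigma_y=w_y+\tilde O(\gamma)$. Part (ii) follows from Lemma 3: apply (5.2) with $e$ and with $-e$, and apply Lemma 7 with $\ell=1$ to the term $V_{xy}$.

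In both cases $F_y$ is $y$-odd. On good configurations,
$$g_y=\theta_y\sigma_{y+e}+\tilde O(\gamma),$$
where $\theta_y=1$ or $\theta_y=\frac12\gamma^{-2}(h_y-h_{y+e})$ respectively. Moreover $|\theta|\preceq1$, $|\nabla\theta|\preceq\gamma$, and changing one spin changes $\theta$ by $O(\gamma)$.

**Step 1: moving the flip.** Let $\rho$ be the uniform probability on a centred square of side comparable to $\ell_1$. Define
$$F_{yz}(\sigma)=F_y(\sigma^{yz})\frac{\mu(\sigma^{yz})}{\mu(\sigma)},\qquad F'_z=\sum_y\rho(z-y)F_{yz}.$$
Then $F_y-F_{yz}$ is $(y,z)$-odd. Flipping $z$ and then exchanging $y,z$ is the same as exchanging and then flipping $y$. So $F_{yz}$ and $F_z'$ are $z$-odd. Also, $F'_z$ depends only on spins within distance $C/\gamma$ of $z$.

On good configurations $|F_y|+|F_{yz}|\preceq|a_y|$. By Lemma 7,
$$\sum_yF_y-\sum_zF_z'\quad\text{has type}\quad(\ell_1\|a\|_2,0).\tag{5.3}$$

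We now show that $F'$ is smaller than $F$. On good configurations, $\mu(\sigma^{yz})/\mu(\sigma)=1+\tilde O(\gamma)$ and $w_y(\sigma^{yz})=\sigma_z+\tilde O(\gamma)$. Hence
$$F_{yz}=a_y\big(\theta_y\sigma_{y+e}\sigma_z+\tilde O(\gamma)\big)\qquad(z\ne y+e).$$
The exceptional term has weight $\rho(e)\le\gamma$. With $\psi_z(y)=\rho(z-y)a_y\theta_y$, we obtain
$$|F'_z|\preceq|\langle\psi_z,\sigma_{\cdot+e}\rangle|+\gamma(\rho*|a|)_z+\gamma|a_{z-e}|.$$
Formula (1.2) applies to every test function, including one that depends on $\sigma$. So the first term is $\preceq\gamma\|\psi_z\|_1+\|\nabla\psi_z\|_1$. The product rule, the bound $\|\nabla\rho\|_1\lesssim\ell_1^{-1}$ and Young's convolution inequality give
$$\|F'\|_p\preceq\ell_1^{-1}[a]_p\qquad(p=1,2)\quad\text{on good configurations}.\tag{5.4}$$

**Step 2: exchanging with distant spins.** Write $F_z'=g_z'w_z$. Here $g'_z$ is independent of $\sigma_z$, and $|g_z'|\lesssim|F'_z|$.

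Let $\rho'$ be the probability on $\Lambda$ proportional to $\varphi(\cdot/\ell_2)$, where $\varphi\ge0$ is a fixed smooth even bump supported in $\{1\le|x|\le2\}$. Suppose that $\rho'(x-z)>0$. Since $\ell_2\gg\gamma^{-1}$, none of $g_z',u_z,u_x$ depends on $\sigma_z$ or $\sigma_x$. Given the other spins, the pair $(\sigma_z,\sigma_x)$ has $\mu$-probability $(1+u_z\sigma_z)(1+u_x\sigma_x)/4$. Put
$$b_{zx}=(1+u_z\sigma_x)(1-u_x\sigma_x),\qquad\tilde q_{zx}=b_{zx}w_z-(1-u_z^2)w_x.$$
The identity $(1+u\sigma)(\sigma-u)=(1-u^2)\sigma$ gives
$$(1+u_z\sigma_z)(1+u_x\sigma_x)\,\tilde q_{zx}=(1-u_z^2)(1-u_x^2)(\sigma_z-\sigma_x).$$
Thus $\tilde q_{zx}$ is $(z,x)$-odd.

Let $b_z=\sum_x\rho'(x-z)b_{zx}$. It is bounded below by a positive constant and does not depend on $\sigma_z$. Let $b_z^x$ be its value when $\sigma_x$ is set to $1$. This change leaves $u_z$ fixed and alters each $u_{x'}$ by $O(K(x-x'))$. Hence $|b_z-b_z^x|\lesssim\ell_2^{-2}$.

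The function $V_{zx}=g_z'\tilde q_{zx}/b_z^x$ is $(z,x)$-odd, and
$$\sum_x\rho'(x-z)V_{zx}=F_z'-\frac{g_z'(1-u_z^2)}{b_z}(\rho'*w)_z+O(\ell_2^{-2}|F'_z|).$$

It remains to bound $\rho'*w$. Let $\psi=\rho'-K*\rho'$. Since $K$ is even with mass one, Taylor's formula gives $\|\psi\|_1+\ell_2\|\nabla\psi\|_1\lesssim(\gamma\ell_2)^{-2}=\gamma^{4/3}$. By (1.2) and (3.3), on good configurations,
$$\rho'*w=\mathfrak d\,\psi*\sigma+\rho'*\mathcal N=\tilde O(\gamma^{7/3}).$$
Lemma 7 and (5.4) now show that $\sum_zF_z'$ has type $(\ell_2\ell_1^{-1}[a]_2,\ \gamma^{7/3}\ell_1^{-1}[a]_1)$. Together with (5.3), this proves (5.2). ∎

We next transfer these static bounds to the process.

**Lemma 9.** *Consider at most $\gamma^{-100}$ deterministic families $(F_r)_{\tau\le r\le s}$, each with its own endpoint $s\le s_*$. Suppose that $F_r$ is one of the sums in Proposition 8, with weights continuous in $r$, and let $(B_r,B_r')$ be its type. With probability at least $1-\gamma^{0.01}$, every family with $s\le\zeta$ satisfies*
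$$\Big|\int_\tau^sF_r(\sigma(r))\,dr\Big|\preceq\gamma^{-1.05}\Big(\int_\tau^sB_r^2\,dr\Big)^{1/2}+\int_\tau^sB_r'\,dr.$$

*Proof.* Let $V_r$ be given by Proposition 8, and let $\mathbb P_\mu$ be the law of the stationary process. The rates are bounded below. The Feynman–Kac bound [13, Appendix 1, Section 7] therefore gives, for $\kappa\in\mathbb R$,
$$\log\mathbb E_\mu e^{\kappa\int V_r(\sigma(r))dr}\le\int\sup_{\mu(\phi^2)=1}\big\{\kappa\mu(V_r\phi^2)-cD(\phi)\big\}dr\le C\kappa^2\int\|V_r\|_*^2\,dr.$$
Let $E$ be the event that $|\int V_r(\sigma(r))dr|>\gamma^{-1.05}(\int\|V_r\|_*^2dr)^{1/2}$ for some family. Chernoff's bound gives $\mathbb P_\mu(E)\le\exp(-c\gamma^{-2.1})$.

On paths after time $\tau$, the relative entropy of $\mathbb P$ with respect to $\mathbb P_\mu$ is the quantity bounded in Lemma 6. By the entropy inequality,
$$\mathbb P(E)\le\frac{\log2+\tilde O(\gamma^{-2.08})}{\log(1/\mathbb P_\mu(E))}\le\gamma^{0.01}.$$
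Finally, $|F_r-V_r|\preceq B_r'$ along the path before time $\zeta$. ∎

**Corollary 10.** *With probability tending to one, $\sup_{s\le\zeta}\|\mathcal R(s)\|_\infty\preceq\gamma^{1.04}$.*

*Proof.* Fix a grid time $s$ and a site $x$. The times $r\le\tau$ and $r\ge s-\tau$ contribute $\preceq\gamma^2\int_0^\tau\varrho\lesssim\gamma^{1.04}$ to $\mathcal R(s,x)$.

For the other times, take $a_r=\nabla_ep_{s-r}(\cdot-x)$ in each coordinate direction $e$. Since $\ell_1\varrho(\tau)\le1$, Lemma 4 gives $[a_r]_1\lesssim\varrho(s-r)$ and $[a_r]_2\lesssim\varrho(s-r)^2$. By Proposition 8(ii), Lemma 9 and (3.5), these times contribute
$$\preceq\gamma^{-1.05+7/6+0.96}+\gamma^{31/6-4}\lesssim\gamma^{1.07},$$
simultaneously for all $x$ and all grid times $s\le\zeta$.

Lastly, $\|\partial_s\mathcal R\|_\infty\lesssim1+\|\mathcal R\|_\infty\lesssim\gamma^{-7}$ deterministically. This extends the bound to all $s\le\zeta$. ∎

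## 6. The noise

Let $Z_\gamma(t)=\mathcal K\mathfrak z(\gamma^{-6}t)$ and
$$\mathbf Z_\gamma=(Z_\gamma,\ Z_\gamma^2-\mathfrak c_\gamma,\ Z_\gamma^3-3\mathfrak c_\gamma Z_\gamma).$$
Put $\lambda_k=\gamma^{-6}\lambda(\gamma^2k)$. For $0<|k|\le2\gamma^{-3/2}$,
$$0\le\mathsf g_\gamma(k)\lesssim|k|^{-2},\qquad|k|^{10/3}\lesssim\lambda_k\lesssim|k|^4.\tag{6.1}$$
For fixed $k$ we have $\mathsf g_\gamma(k)\to|k|^{-2}$ and $\lambda_k\to|k|^4$. Let $\bar Z_\gamma$ be the centred Gaussian field with covariance
$$\Sigma_\gamma(t,x;t',x')=\sum_{0<|k|\le\gamma^{-3/2}}\mathsf g_\gamma(k)e^{ik\cdot(x-x')}\big(e^{-|t-t'|\lambda_k}-e^{-(t+t')\lambda_k}\big).$$

**Lemma 11.** *For each $n$, uniformly in $(t_i,x_i)\in[0,T]\times\mathbb T^2$,*
$$\Big|\mathbb E\prod_{i=1}^nZ_\gamma(t_i,x_i)-\mathbb E\prod_{i=1}^n\bar Z_\gamma(t_i,x_i)\Big|\lesssim_n\gamma^{1/300}.$$

*Proof.* Let $s_i=\gamma^{-6}t_i$ and $\psi_r^i=\gamma^{-1}p_{s_i-r}*K(Lx_i-\cdot)$. Then $Z_\gamma(t_i,x_i)$ is the terminal value of the martingale
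$$Y^i(s)=\sum_b\int_0^{s\wedge s_i}\nabla_b\psi_r^i\,d\tilde M_b(r).$$
Placing the derivatives on either factor of the convolution gives
$$\|\nabla^m\psi_r^i\|_q\preceq\gamma^{-1}\bar\varrho(s_i-r)^{m+2-2/q}\qquad(m=1,2).\tag{6.2}$$
In particular the jumps of $Y^i$ are $O(\gamma)$. Write $\Sigma_{ij}=\Sigma_\gamma(t_i,x_i;t_j,x_j)$. Plancherel's formula, Poisson summation and $\mathfrak d=1+O(\gamma^2)$ give
$$2\int_0^{s_i\wedge s_j}\langle\nabla\psi_r^i,\nabla\psi_r^j\rangle\,dr=\Sigma_{ij}+O(\gamma).\tag{6.3}$$
Since the rates are bounded, the brackets $Q_{ij}(s)=\langle Y^i,Y^j\rangle_s$ are deterministically $O(\log L)$.

Before time $\zeta$ we have $d\langle\tilde M_b\rangle/ds=2-2\sigma_x\sigma_y+\tilde O(\gamma^2)$, and afterwards this density equals $2$. To estimate the contribution of $\sigma_x\sigma_y$, take $a_r=\nabla_e\psi_r^i\nabla_e\psi_r^j$. By (6.2), with $\bar\varrho$ evaluated at $s_i\wedge s_j-r$,
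$$[a_r]_1\preceq\gamma^{-2}\bar\varrho^4,\qquad[a_r]_2\preceq\gamma^{-2}\bar\varrho^5.$$
By (3.5), $\int[a_r]_1dr\preceq1$ and $\int[a_r]_2^2dr\preceq\gamma^4$.

The times $r\le\tau$ contribute $\preceq\tau\gamma^2=\gamma^{0.08}$. For later times, apply Proposition 8(i) and Lemma 9 with all grid times in $[\tau,s_i\wedge s_j]$ as endpoints; a last incomplete cell is negligible. Outside an event of probability $\gamma^{0.01}$, these times contribute $\preceq\gamma^{-1.05-5/6+2}+\gamma\lesssim\gamma^{0.1}$. Hence
$$\|Q_{ij}(s_*)-\Sigma_{ij}\|_{L^2}\lesssim\gamma^{0.005}\log L.\tag{6.4}$$

Consider the polynomial
$$U(y,Q)=\exp\Big(\tfrac12\sum_{i,j}(\Sigma_{ij}-Q_{ij})\partial_i\partial_j\Big)\,y_1\cdots y_n.$$
By Wick's formula, $U(0,0)$ is the Gaussian moment. In Itô's formula for $U(Y(s),Q(s))$, the derivative in $Q$ cancels the compensator of the second-order jump terms. The third-order remainder has expectation $O(\gamma(\log L)^{C_n})$, by the bounds on jumps and brackets and Burkholder's inequality. Finally, (6.4) gives
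$$\mathbb E\Big|U(Y(s_*),Q(s_*))-\prod_iY^i(s_*)\Big|\lesssim_n\gamma^{0.005}(\log L)^{C_n}.\qquad∎$$

**Proposition 12.** *$\mathbf Z_\gamma\to\mathbf Z$ in law in $D([0,T];\mathcal C^{-\nu})\times L^{12}(0,T;\mathcal C^{-\nu})^2$.*

*Proof.* **The first component.** By Lemma 11 and the method of moments, the Fourier coefficients of $Z_\gamma$ at finitely many times converge jointly to those of $Z_1$.

Burkholder's inequality, (6.1) and (6.3) give
$$\|P_j(Z_\gamma(t)-Z_\gamma(t'))(x)\|_{L^p}\lesssim_p\min(1,2^{4j}|t-t'|)^{1/2}+\gamma^{1/2}.$$
Distinct rescaled grid times satisfy $|t-t'|\ge T\gamma^{36}$. For such times the right side is $\lesssim(2^{4j}|t-t'|)^\theta$ whenever $0<\theta\le1/72$. By Besov embedding and Kolmogorov's criterion, the piecewise linear interpolations of $Z_\gamma$ are tight in $C([0,T];\mathcal C^{-\alpha})$ for every $\alpha>0$.

On $\Omega_0$ the interpolation is uniformly within $O(\gamma)$ of $Z_\gamma$. Indeed, each cell contains at most one jump, and between jumps $\|\partial_s\mathfrak z\|_\infty\lesssim1+\|\mathfrak z\|_\infty$. Thus $Z_\gamma\to Z_1$ in law.

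**The other components.** For $m=2,3$, let $Y_{\gamma,n}$ be the $m$-th component of $\mathbf Z_\gamma$ minus $\mathcal W_n^m(Z_\gamma)$. Each map $\mathcal W_n^m$ is continuous. By Besov embedding it therefore suffices to prove, for small $\alpha>0$ and large even $p$, that
$$\lim_{n\to\infty}\limsup_{\gamma\to0}\sum_j2^{-j\alpha p}\int_0^T\!\!\int_{\mathbb T^2}\mathbb E\big(P_jY_{\gamma,n}(t,x)\big)^p\,dx\,dt=0.\tag{6.5}$$
Fix $n$. Each expectation is a combination of moments of $Z_\gamma$ of order at most $3p$. The coefficients have total mass $O((\log L)^p)$, uniformly in $j$. By Lemma 11 we may replace $Z_\gamma$ by $\bar Z_\gamma$.

First renormalise $\bar Z_\gamma$ and $\Pi_n\bar Z_\gamma$ by their actual variances. By (6.1), the $j$-th block of the difference of their Wick powers has variance at most
$$C\sum_{\substack{|k_1+\dots+k_m|\lesssim2^j\\ \max|k_i|\ge n,\ k_i\neq0}}\ \prod_i|k_i|^{-2}\lesssim2^{j\alpha}n^{-\alpha/2}\qquad(m=1,2,3).$$
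Gaussian hypercontractivity gives (6.5) for these Wick powers.

It remains to account for the constants $\mathfrak c_\gamma-\operatorname{Var}\bar Z_\gamma(t,x)$ and $\mathfrak c^{(n)}-\operatorname{Var}\Pi_n\bar Z_\gamma(t,x)$. As $\gamma\to0$ and then $n\to\infty$, both converge in every $L^p(0,T)$ to $\sum_{k\ne0}|k|^{-2}e^{-2t|k|^4}$. This follows by dominated convergence from (6.1) and
$$\sum_{k\neq0}|k|^{-2}e^{-ct|k|^{10/3}}\lesssim1+|\log t|.$$
Their contributions therefore cancel in the limit, which proves (6.5). The same Gaussian estimates, applied to $Z_1$, construct $Z_2,Z_3$ and give (1.4). ∎

## 7. Conclusion

### 7.1 Proof of Theorem 1

By Proposition 12 and Skorokhod representation, we may realise all the systems on one probability space so that $\mathbf Z_\gamma\to\mathbf Z$ almost surely. Since $Z_1$ is continuous, the first component converges uniformly in time. Let $v$ be given by Theorem 2. Put $T_\gamma=\gamma^6\zeta$ and $v_\gamma=X_\gamma-Z_\gamma$. By (3.6), $v_\gamma$ is continuous on $[0,T_\gamma]$. Below, $o(1)$ denotes a quantity that tends to zero in probability, uniformly in time.

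**Step 1: the equation for $v_\gamma$.** Let $\mathsf S_t^\gamma$ and $\mathsf G_t^\gamma$ be the Fourier multipliers
$$\chi(\gamma^{3/2}k)e^{-t\lambda_k}\qquad\text{and}\qquad-\chi(\gamma^{3/2}k)\,\gamma^{-4}\omega(\gamma^2k)\,\hat J(\gamma k)\,e^{-t\lambda_k}.$$
We use three facts about $\mathcal K$.

- Since $\hat J$ decays rapidly, frequencies above $\gamma^{-3/2}$ contribute $O(\gamma^\infty)\|f\|_\infty$ to $\mathcal Kf$, in every smooth norm.
- If $\|\partial^mF\|_{L^\infty}\lesssim_m\gamma^{-3-|m|}$ for all $m$, then Poisson summation gives $\mathcal K(F(\cdot/L))=\gamma^{-1}\hat J(-i\gamma\nabla)F+O(\gamma^\infty)$.
- $\|\mathcal Kf\|_{\mathcal C^{2\nu}}\lesssim\gamma^{-1-2\nu}\|f\|_\infty$.

The second fact applies to
$$F=\tfrac13X_\gamma^3-(\mathfrak c_\gamma+A)X_\gamma=\mathcal F(v_\gamma,\mathbf Z_\gamma).$$
By (3.3), $\mathcal N=\gamma^3F(\cdot/L)+\tilde O(\gamma^4)$. Apply $\mathcal K$ to (3.6), and use (3.5) and Corollary 10. For $t\le T_\gamma$ we get
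$$v_\gamma(t)=\mathsf S_t^\gamma X_\gamma(0)+\int_0^t\mathsf G^\gamma_{t-r}\mathcal F(v_\gamma,\mathbf Z_\gamma)(r)\,dr+e_\gamma(t),\tag{7.1}$$
where $\sup_{t\le T_\gamma}\|e_\gamma(t)\|_{\mathcal C^{2\nu}}\le\gamma^{0.03}$ with probability tending to one.

**Step 2: stability.** By (3.4), (6.1) and the argument of Lemma 4, for $t\le T$,
$$\|\mathsf S_t^\gamma P_j\|_{L^\infty\to L^\infty}+2^{-2j}\|\mathsf G_t^\gamma P_j\|_{L^\infty\to L^\infty}\lesssim\exp(-ct2^{10j/3}).$$
On each fixed block the multipliers converge, uniformly in $t\le T$, to those of $e^{-t\Delta^2}$ and $\Delta e^{-t\Delta^2}$. On high blocks the two operators are bounded by $Ct^{-\nu}2^{-10\nu j/3}$ and $Ct^{-2/3}2^{-2j/9}$. Both gain more than $3\nu$ derivatives. Hence, as maps $\mathcal C^{-\nu}\to\mathcal C^{2\nu}$,
$$\|\mathsf S_t^\gamma-e^{-t\Delta^2}\|=o(1)\,t^{-\nu},\qquad\|\mathsf G_t^\gamma-\Delta e^{-t\Delta^2}\|=o(1)\,t^{-2/3}.$$
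By uniform boundedness and the density of smooth functions, we also have $\mathsf S_t^\gamma X_\gamma(0)\to e^{-t\Delta^2}X_0$ in $\mathcal C^{-\nu}$, uniformly in $t$.

Let $\delta(t)=t^\nu\|v_\gamma(t)-v(t)\|_{\mathcal C^{2\nu}}$. This function is continuous on $[0,T_\gamma]$ and vanishes at $0$. As long as $\delta\le1$, (2.1) and (2.2) show that the integrals in (7.1) and (1.5) differ in $\mathcal C^{2\nu}$ by at most $o(1)+C\|\delta\|_{L^{12}(0,t)}$. Here $C$ is random, finite and independent of $\gamma$. Thus
$$\delta(t)\le o(1)+C\|\delta\|_{L^{12}(0,t)}.$$
Gronwall's inequality for $\delta^{12}$ and continuity give $\sup_{t\le T_\gamma}\delta(t)=o(1)$. Returning to (7.1), we conclude that
$$\sup_{t\le T_\gamma}\|X_\gamma(t)-X(t)\|_{\mathcal C^{-\nu}}\to0\quad\text{in probability}.\tag{7.2}$$

**Step 3: removing the stopping time.** By the first fact in Step 1,
$$\|X_\gamma(t)\|_{L^\infty}\lesssim\gamma^{-3\nu/2}\|X_\gamma(t)\|_{\mathcal C^{-\nu}}+1.$$
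By (7.2) and (3.3), with probability tending to one we therefore have $\|\mathcal N(\sigma(s))\|_\infty\le\gamma^{3-5\nu}$ for all $s<\zeta$.

Insert this bound into (3.6), and use (3.1), (3.5), Lemma 5 and Corollary 10. With probability tending to one, at every grid time $s\le\zeta$,
$$N(\sigma(s))\lesssim\gamma^{-\nu}\log L+\gamma^{-1}\gamma^{-2}\gamma^{3-5\nu}+1\lesssim\gamma^{-5\nu}.$$
On $\Omega_0$, at most one jump separates $\zeta$ from the preceding grid time. So $\sigma(\zeta)\in\mathcal G$, which forces $\zeta=s_*$. Hence $\mathbb P(T_\gamma=T)\to1$, and (7.2) proves the theorem. ∎

### 7.2 Product initial data

Given $X_0\in\mathcal C^{-\nu}$, take independent spins with means $m_x=\gamma(\Pi_{\gamma^{-1/2}}X_0)(x/L)$. We check the hypotheses of Theorem 1.

By (3.1), $N(m)\lesssim\gamma^{-\nu/2}$. The kernels of $\gamma\Gamma$ and $\nabla\Gamma$ have $\ell^2$ norm $O(\sqrt{\log L})$. So (3.2) and Hoeffding's inequality give $N(\sigma-m)\lesssim\log L$ with probability tending to one. This proves (1.6).

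Next, $\mathcal Km\to X_0$ in $\mathcal C^{-\nu}$. The variable $P_j\mathcal K(\sigma-m)(x)$ is a linear combination of independent bounded centred variables. Its coefficients have $\ell^1$ norm $O(\gamma^{-1})$ and supremum norm $O(\gamma^3\min(2^{2j},\gamma^{-2}))$. Its $L^p$ norms are therefore $O_p(\min(1,\gamma2^j))$. Besov embedding gives $\mathcal K(\sigma-m)\to0$ in $\mathcal C^{-\nu}$ in probability. Hence $X_\gamma(0)\to X_0$, and Theorem 1 applies.
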